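\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sos}{\operatorname{SOS}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sep}{\mathcal{S}}

\title{\bf Fourth-root approximation of tensor spectral norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral norm of a tensor is the strength of its leading rank-one component, and estimating it is a basic problem in multiway data analysis, polynomial optimization and quantum information. For an arbitrary $n\times n\times n$ tensor, the approximation ratio attainable in polynomial time has stood at $n^{1/2}$ up to logarithmic factors, although random tensors suggest a barrier only at $n^{1/4}$. We close this gap. For every $\varepsilon>0$, the sum-of-squares relaxation of some constant degree approximates the spectral norm within $O(n^{1/4+\varepsilon})$ for every tensor of order three, and within $O(n^{1/2+\varepsilon})$ for every tensor of order four. Both exponents are half of the previous ones and are optimal for relaxations of constant degree. Every higher order gains a factor of $n^{1/2-\varepsilon}$. The proof splits the moment matrices of a feasible solution by ordinary eigenvalue decomposition, and shows that once their Frobenius norms stabilize, they can be replaced by a genuine mixture of product vectors at small cost.
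\end{abstract}

\section{Introduction}\label{sec1}

Arrays with three or more indices arise as higher moments of latent variable models, as coefficients of polynomials and as states of composite quantum systems. In each setting one needs the largest correlation of the array with a rank-one array, which is its spectral or injective norm. For matrices this is an eigenvalue problem. From order three onward it is NP-hard \citep{HL13}, and the question becomes how well it can be approximated in polynomial time.

Existing guarantees fall into two groups. The first concerns arbitrary tensors of order $p$ and side $n$. \citet{HLZ10} obtained the ratio $n^{(p-2)/2}$, and \citet{So11} sharpened it to $O((n/\log n)^{(p-2)/2})$, in parallel with the result of \citet{KN08} on the hypercube. \citet{BGGLT17} showed that the sum-of-squares (SOS) relaxation of degree $D$ achieves $O_p((n/D)^{(p-2)/2})$. All of these have exponent $(p-2)/2$ in polynomial time. Smaller exponents have been obtained for special inputs, such as polynomials with nonnegative coefficients \citep{BGGLT17} and $2\to q$ matrix norms \citep{HT26}.

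The second group concerns random tensors, mostly in connection with tensor principal component analysis \citep{RM14}. There SOS certifies the norm within about $n^{(p-2)/4}$ \citep{HSS15,BGL17}, and no constant degree does polynomially better \citep{HKPRSS17}. The two exponents differ by a factor of two. The analysis for random tensors rests on cancellation among independent entries, so it does not say whether structured tensors can be much harder.

We show that for orders three and four they cannot. Our main contribution is that constant-degree SOS attains the ratio $O(n^{(p-2)/4+\varepsilon})$ on every tensor of order $p\in\{3,4\}$. With the lower bound for random tensors, this determines the best exponent attainable at constant degree. A second contribution is the tool behind this bound, a comparison between the moment matrices of an arbitrary pseudo-expectation and mixtures of product vectors. Finally, we obtain polynomial improvements for all higher orders, for cubic and quartic forms on the sphere, and for the best separable state problem. Our guarantees concern the value of the norm. We do not construct vectors attaining them.

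Section~\ref{sec2} sets up the problem and the relaxation. Section~\ref{sec3} states the results, Section~\ref{sec4} gives applications, and Section~\ref{sec5} describes what remains open. Complete proofs are in the Supplementary Material.

\section{Moment relaxation of the spectral norm}\label{sec2}

\subsection{Problem setting}

Let $T\in\R^{d_1}\otimes\cdots\otimes\R^{d_p}$ with $d_1\le\cdots\le d_p\le n$. We identify $T$ with its multilinear form and define
\[
\|T\|=\max\{T(x_1,\dots,x_p):\ \|x_1\|_2=\cdots=\|x_p\|_2=1\}.
\]
For a matrix this is the operator norm. We write $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the nuclear norm of a matrix. An estimate $\widehat v$ has ratio $\alpha$ if $\|T\|\le\widehat v\le\alpha\|T\|$.

For a tensor $N\in E_1\otimes\cdots\otimes E_L$, the Kronecker power $N^{\boxtimes k}$ is $N^{\otimes k}$ regarded as a tensor of order $L$ with modes $E_1^{\otimes k},\dots,E_L^{\otimes k}$. The sequence $\|N^{\boxtimes k}\|$ is supermultiplicative, so we may set
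\[
\|N\|_{\reg}=\sup_k\|N^{\boxtimes k}\|^{1/k}=\lim_{k\to\infty}\|N^{\boxtimes k}\|^{1/k}.
\]
A product vector in $(\R^d)^{\otimes m}$ is $u=u_1\otimes\cdots\otimes u_m$ with all $\|u_i\|_2=1$. Let $\Sep_m$ be the convex hull of the matrices $uu^T$ over product vectors $u$.

\subsection{Estimation by semidefinite programming}

Let $D\ge 2p$ be even. A pseudo-expectation of degree $D$ is a linear functional $\pE$ on real polynomials of degree at most $D$ in $x_1,\dots,x_p$ such that
\[
\pE\,1=1,\qquad \pE f^2\ge0,\qquad \pE\big[f\cdot(\|x_j\|_2^2-1)\big]=0
\]
whenever these expressions are defined. The estimate is the value of the standard relaxation
\begin{equation}\label{sos}
\sos_D(T)=\max_{\pE}\ \pE\,T(x_1,\dots,x_p).
\end{equation}
Point evaluations are feasible, so $\sos_D(T)\ge\|T\|$. Problem \eqref{sos} is a semidefinite program of size $n^{O(D)}$.

The usual analysis replaces $x_1$ by a random vector, at a cost of $d_1^{1/2}$. We instead track a quantity that differs from length by at most $d_1^{1/4}$. For a vector $\xi$ of $d$ polynomials, define its moment matrices and overlaps by
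\begin{equation}\label{overlap}
K_\ell(\xi)=\pE\big[\xi^{\otimes\ell}(\xi^{\otimes\ell})^T\big],\qquad
\omega_\ell(\xi)=\|K_\ell(\xi)\|_F^{1/\ell}.
\end{equation}
For a true distribution, $\omega_\ell$ is the $L^{2\ell}$ norm of the inner product of two independent copies of $\xi$. In general $\omega_\ell$ is nondecreasing in $\ell$ (Lemma~\ref{lem1}), and
\begin{equation}\label{length}
\pE\|\xi\|_2^2=\tr K_1(\xi)\le\sqrt d\,\omega_1(\xi).
\end{equation}

For order three, take $\xi=T(\cdot,x_2,x_3)$. Under a true distribution $\omega_\ell(\xi)\le\|T\|^2$. We will show that this inequality survives, up to $n^{\varepsilon}$, under every pseudo-expectation of large constant degree. The fourth root then follows from \eqref{length}. The difficulty is that $\|T\|$ controls $T^{\boxtimes m}$ directly only on product vectors, whereas the leading eigenvectors of $K_m(\xi)$ need not be of that form.

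\section{Theoretical properties}\label{sec3}

We begin with an auxiliary inequality for Kronecker powers.

\begin{proposition}[Kronecker powers]\label{prop1}
Every real tensor $N$ of order $L$ satisfies
\[
\|N^{\boxtimes2}\|^{1/2}\le\|N\|_{\reg}\le2^{L/4}\|N^{\boxtimes2}\|^{1/2}.
\]
\end{proposition}

This is a weak multiplicativity statement in the sense of \citet{Mon13}. It serves here as a tool, and we claim no priority for it. The proof we give combines the reflection argument of \citet{Lieb89}, which replaces a matrix by its absolute value, with the symmetric subspace bound used by \citet{CKR09}.

The next result applies where the overlaps have stopped growing. Fix an integer $R\ge16$ and put $\kappa_i=R^{\,i-R-3}$. Let $g(\ell)=2^\ell\ell^2$, and let $\Lambda$ be the $(R+1)$-fold iterate of $g$. In this section $\xi$ has $d\le n$ coordinates. In Condition~\ref{cond1} and Proposition~\ref{prop2}, $\pE$ has degree at least $2\Lambda(\ell)\deg\xi$.

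\begin{condition}\label{cond1}
For an even integer $\ell\ge2$, we have $\omega_{\Lambda(\ell)}(\xi)\le1$ and $\omega_\ell(\xi)\ge n^{-\kappa_0}$.
\end{condition}

Condition~\ref{cond1} is not an assumption on $T$. It will be arranged by rescaling $\xi$ and choosing $\ell$ by the pigeonhole principle.

\begin{proposition}[Comparison with product vectors]\label{prop2}
Under Condition~\ref{cond1}, if $n^{\kappa_0}\ge24\Lambda(\ell)^2$, then there are $m\le\Lambda(\ell)$ and a real square matrix $W$ such that
\[
WW^T\in\Sep_m\qquad\text{and}\qquad
\pE\langle\xi^{\otimes m},W\xi^{\otimes m}\rangle\ge n^{-11m/R}.
\]
\end{proposition}

Every matrix with $WW^T\in\Sep_m$ has Frobenius norm one. Over all matrices of Frobenius norm one, the largest value of the left side is $\|K_m(\xi)\|_F\le1$. Requiring $WW^T$ to be a true mixture of product vectors therefore costs only $n^{11/R}$ per tensor factor. The proof doubles a tensor repeatedly by the Cauchy--Schwarz inequality, as in the theory of uniformity norms \citep{Gow01}. Passing to a scale where moments stabilize is related to the reweighting method of \citet{BKS17}.

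\begin{proposition}[Overlap inequality]\label{prop3}
For every $\eta>0$ and $\ell\ge1$ there are integers $\ell'$ and $n_0$ with the following property. Let $n\ge n_0$, and let $T$ be a tensor of order four with $\|T\|\le1$ and all sides at most $n$, in any order. Let $w$ be a vector of $d_w$ polynomials, and put $\xi=T(\cdot,w,x_3,x_4)$. Then every pseudo-expectation of degree at least $2\ell'(\deg w+2)$ satisfies
\[
\omega_\ell(\xi)\le n^{\eta}\,d_w\,\omega_{\ell'}(w).
\]
\end{proposition}

The case $d_w=1$, $w=1$ is the inequality announced in Section~\ref{sec2}. For order four we apply the proposition along a power iteration in two of the modes.

\begin{theorem}[Approximation ratio]\label{theo1}
For every $\varepsilon>0$ there are constants $D$ and $C$ such that every real tensor $T$ with sides $d_1\le\cdots\le d_p\le n$ satisfies
\begin{align*}
\|T\|&\le\sos_D(T)\le C\,n^{\varepsilon}\,d_1^{1/4}\,\|T\| &&\text{if }p=3,\\
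\|T\|&\le\sos_D(T)\le C\,n^{\varepsilon}\,(d_1d_2)^{1/4}\,\|T\| &&\text{if }p=4.
\end{align*}
In particular, the spectral norm of a rational tensor can be approximated in deterministic polynomial time with ratio $O(n^{1/4+\varepsilon})$ for order three and $O(n^{1/2+\varepsilon})$ for order four.
\end{theorem}

Theorem~\ref{theo1} needs no symmetry, sign, sparsity or randomness assumption. It also improves the exponent $(p-2)/2$ at every higher order.

\begin{corollary}\label{cor1}
For every $p\ge4$ and $\varepsilon>0$ there are $D$ and $C$ such that $\sos_D(T)\le Cn^{(p-3)/2+\varepsilon}\|T\|$ for all $T\in(\R^n)^{\otimes p}$.
\end{corollary}

To state the optimality of Theorem~\ref{theo1}, define the exponent of the integrality gap by
\[
\gamma_p(D)=\limsup_{n\to\infty}\ \log_n\ \max_{0\ne T\in(\R^n)^{\otimes p}}\frac{\sos_D(T)}{\|T\|}.
\]

\begin{theorem}[Optimality of the exponents]\label{theo2}
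We have $\inf_D\gamma_3(D)=1/4$ and $\inf_D\gamma_4(D)=1/2$.
\end{theorem}

The lower bounds here are due to \citet{HKPRSS17}. The same exponents are a plausible limit for all efficient algorithms. Indeed, an estimate with ratio $n^{(p-2)/4-\varepsilon}$ would distinguish a standard Gaussian tensor from the same tensor plus a rank-one spike of norm $n^{p/4-\varepsilon/2}$, which is conjectured to be impossible in polynomial time.

\section{Application to polynomial optimization and separable states}\label{sec4}

For a positive semidefinite operator $M$ on $\mathbb C^n\otimes\mathbb C^n$, the best separable state value is
\[
h_{\mathrm{Sep}}(M)=\max_{\|x\|_2=\|y\|_2=1}\langle x\otimes y,M(x\otimes y)\rangle .
\]
Many problems in quantum information reduce to it \citep{HM13}. The largest eigenvalue of $M$ approximates it with ratio $n$.

\begin{corollary}\label{cor2}
For every $\varepsilon>0$, the following quantities can be approximated in deterministic polynomial time.
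\begin{enumerate}
\item[(a)] The maximum of $|f|$ on the unit sphere of $\R^n$, with ratio $O(n^{1/4+\varepsilon})$ for cubic forms $f$ and $O(n^{1/2+\varepsilon})$ for quartic forms.
\item[(b)] The value $h_{\mathrm{Sep}}(M)$, with ratio $O(n^{1/2+\varepsilon})$.
\end{enumerate}
\end{corollary}

Part (b) holds however small $h_{\mathrm{Sep}}(M)$ is relative to $\|M\|$. It complements the subexponential algorithm of \citet{BKS17}, which treats the case where a separable state attains $\|M\|$.

\section{Discussion}\label{sec5}

For orders three and four, random tensors are the hardest inputs for constant-degree SOS, up to a factor $n^{\varepsilon}$. Three limitations remain. The degree produced by our proof is a tower-type function of $1/\varepsilon$, so the result is not a practical algorithm. Proposition~\ref{prop1} passes through arbitrarily high Kronecker powers, so we obtain no efficient rounding procedure. For $p\ge5$ we do not reach the exponent $(p-2)/4$, because our argument inserts the matrix $W$ into only one mode of $T$.

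\newpage
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\begin{center}
{\large\bf Supplementary Material to ``Fourth-root approximation of tensor spectral norms''}
\end{center}

\noindent Lemmas~\ref{lem1} and~\ref{lem2} are stated and proved at the end, independently of the other results.

\subsection*{Proof of Proposition~\ref{prop1}}

The first inequality holds by definition. For the second, assume $N\ne0$ and fix $k\ge2$. Label the $2k$ copies of $N$ by slots $(i,+)$ and $(i,-)$, $1\le i\le k$. Let $\mathcal X$ be the compact set of maximizers of
\[
F(y)=N^{\boxtimes2k}(y_1,\dots,y_L)
\]
over unit vectors $y_j\in E_j^{\otimes2k}$.

\smallskip
\textit{Step 1. Reflecting a maximizer.} A reflection is a partition of the slots into $k$ ordered pairs. It turns each $y_j$ into a square matrix, with rows indexed by the first slots of the pairs and columns by the second. With $\psi=N^{\boxtimes k}$ regarded as a vector,
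\[
F(y)=\psi^T(y_1\otimes\cdots\otimes y_L)\psi .
\]
Take singular value decompositions $y_j=U_jS_jV_j^T$, and put $y_j'=U_jS_jU_j^T$ and $y_j''=V_jS_jV_j^T$. These again have Frobenius norm one. The Cauchy--Schwarz inequality for the vectors $(\bigotimes_jS_j^{1/2}U_j^T)\psi$ and $(\bigotimes_jS_j^{1/2}V_j^T)\psi$ gives $F(y)\le\sqrt{F(y')F(y'')}$. Hence $y\in\mathcal X$ implies $y',y''\in\mathcal X$.

\smallskip
\textit{Step 2. Selecting a symmetric maximizer.} Let $\theta_0$ pair $(i,+)$ with $(i,-)$ for every $i$. For $a\ne b$, let $\theta_{ab}$ pair $(a,+)$ with $(b,-)$ and $(a,-)$ with $(b,+)$, and agree with $\theta_0$ elsewhere.

Let $A=ZZ^*$, where $Z$ is a square matrix of size $\dim E_j$ with independent standard complex Gaussian entries. Put $\Omega_j=\E A^{\otimes k}$, with the row and column of the $i$th factor in slots $(i,+)$ and $(i,-)$. This tensor is real because $\bar A$ has the law of $A$. Under $\theta_0$ it is the positive definite matrix $\E A^{\otimes k}$. Since $A$ is Hermitian, under $\theta_{ab}$ it is
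\[
\E\big[\operatorname{vec}(A)\operatorname{vec}(A)^*\otimes A^{\otimes(k-2)}\big].
\]
This matrix is also positive definite, because $A\succ0$ almost surely and every set of values of $A$ of probability one spans all complex matrices.

Choose $y\in\mathcal X$ maximizing $\Gamma(y)=\sum_j\langle y_j,\Omega_j\rangle$. Fix one of the above reflections and write $y_j=\sum_r s_{jr}u_{jr}v_{jr}^T$ with singular values $s_{jr}>0$. By Step 1,
\[
0\ge\Gamma(y')+\Gamma(y'')-2\Gamma(y)=\sum_{j,r}s_{jr}(u_{jr}-v_{jr})^T\Omega_j(u_{jr}-v_{jr}).
\]
Thus $u_{jr}=v_{jr}$, and each $y_j$ is a symmetric matrix. In other words, $y_j$ is invariant under the involution of the slots defined by the reflection. The product of the involutions $\theta_0$ and $\theta_{ab}$ exchanges $(a,\pm)$ with $(b,\pm)$ and fixes the other slots. Therefore $y_j$ lies in the symmetric subspace of $(E_j\otimes E_j)^{\otimes k}$.

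\smallskip
\textit{Step 3. Passing to the limit.} Let $v_j$ be uniform on the unit sphere of the complexification of $E_j\otimes E_j$. The projection onto the symmetric subspace is $D_j\,\E[v_j^{\otimes k}(v_j^{\otimes k})^*]$, where its dimension satisfies $D_j\le(k+1)^{(\dim E_j)^2}$. Hence $y_j=D_j\,\E[c_j(v_j)v_j^{\otimes k}]$ with $|c_j|\le1$. Splitting each $v_j$ into real and imaginary parts gives $|N^{\boxtimes2}(v_1,\dots,v_L)|\le2^{L/2}\|N^{\boxtimes2}\|$. It follows that
\[
\|N^{\boxtimes2k}\|=F(y)\le D_1\cdots D_L\,\big(2^{L/2}\|N^{\boxtimes2}\|\big)^k .
\]
Take the $2k$th root and let $k\to\infty$. \qed

\subsection*{Proof of Proposition~\ref{prop2}}

Write $K_j=K_j(\xi)$. By Condition~\ref{cond1} and Lemma~\ref{lem1}, $\|K_j\|_F\le1$ for $j\le\Lambda(\ell)$. For $\rho\ge0$, let $K_j^{(\rho)}$ be obtained from $K_j$ by setting to zero all eigenvalues greater than $n^{-\rho j/2}$.

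\smallskip
\textit{Step 1. Choosing a level and an eigenvalue threshold.} For $0\le i\le R+1$, call $(i,m)$ admissible if $m$ is a positive even integer, $m\le g^{\circ i}(\ell)$, and
\[
\|K_m^{(i/R)}\|_F\ge n^{-\kappa_im}.
\]
The pair $(0,\ell)$ is admissible since $K_\ell^{(0)}=K_\ell$. No pair $(R+1,m)$ is admissible, because
\[
\|K_m^{(1+1/R)}\|_F\le d^{m/2}n^{-(1+1/R)m/2}\le n^{-m/(2R)}<n^{-\kappa_{R+1}m}.
\]
Take an admissible $(i,m)$ with $i$ maximal, and put $K'=K_m^{(i/R)}$, $s=\kappa_i$ and $L=2m$. Then $g(m)\le\Lambda(\ell)$ and
\begin{equation}\label{Kprime}
\|K'\|_F\ge n^{-sm},\qquad\|K'\|\le n^{-iL/(4R)} .
\end{equation}
Maximality of $i$ and $\kappa_{i+1}=Rs$ give
\begin{equation}\label{tail}
\|K_J^{((i+1)/R)}\|_F\le n^{-RsJ}\qquad\text{for }J=2^tm,\ 0\le t<m.
\end{equation}

\textit{Step 2. Duality.} Define
\[
\nu=\max_{\Sigma\in\Sep_m}\|K'\Sigma^{1/2}\|_*,\qquad h(G)=\max_{\Sigma\in\Sep_m}\tr(G\Sigma).
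\]
We have $\nu>0$ because $d^{-m}I\in\Sep_m$. For each $\Sigma\succeq0$,
\[
\inf_{G\succ0}\big\{\tr(G\Sigma)+\tr(G^{-1}K'^2)\big\}\le2\|K'\Sigma^{1/2}\|_* .
\]
When $\Sigma$ and $K'$ are invertible, this follows by taking $G=\Sigma^{-1/2}(\Sigma^{1/2}K'^2\Sigma^{1/2})^{1/2}\Sigma^{-1/2}$. In general, add a small multiple of $I$ to $\Sigma$ and $K'^2$ and let it tend to zero. The expression in braces is linear in $\Sigma$ and convex in $G$, and $\Sep_m$ is compact and convex. By the minimax theorem \citep{Sion58}, some $G\succ0$ satisfies
\[
h(G)+\tr(G^{-1}K'^2)\le3\nu .
\]
Let $Q$ project onto the eigenvectors of $G$ with eigenvalues above $\lambda=\|K'\|_F^2/(6\nu)$. From $I-Q\preceq\lambda G^{-1}$ and $Q\preceq G/\lambda$ we get
\begin{equation}\label{Q}
\|QK'\|_F^2\ge\tfrac12\|K'\|_F^2,\qquad h(Q)\le18\nu^2/\|K'\|_F^2 .
\end{equation}

\textit{Step 3. Bounding $h(Q)$ from below.} Regard the matrix $N=QK'/\|QK'\|_F$ as a tensor in $(\R^d)^{\otimes L}$. Since $K'K_m=K'^2$,
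\begin{equation}\label{signal}
\pE\langle N,\xi^{\otimes L}\rangle=\frac{\tr(QK'^2)}{\|QK'\|_F}=\|QK'\|_F\ge n^{-sL}.
\end{equation}
By \eqref{tail} and \eqref{signal}, Lemma~\ref{lem2} applies with $\rho=(i+1)/R$ and gives
\begin{equation}\label{lower}
\|N\|_{\reg}\ge\tfrac12\,n^{-L\{(i+1)/(4R)+s+2/R\}} .
\end{equation}

For an upper bound, note that $\|N^{\boxtimes2}\|$ is the maximum of $\langle N^TaN,b\rangle$, where $a$ and $b$ are tensor products of $m$ matrices of size $d\times d$ and Frobenius norm one. Such an $a$ has $a^Ta\in\Sep_m$, so $\|QaQ\|_F^2\le\tr(Qa^Ta)\le h(Q)$. Therefore
\[
\|N^{\boxtimes2}\|\le\max_a\|N^TaN\|_F\le\frac{\|K'\|^2\,h(Q)^{1/2}}{\|QK'\|_F^2}.
\]
Proposition~\ref{prop1}, \eqref{Kprime} and \eqref{signal} now yield
\[
\|N\|_{\reg}\le2^{L/4}\,n^{-iL/(4R)+sL}\,h(Q)^{1/4}.
\]
Compare this with \eqref{lower}. Using $2^{1+L/4}\le n^{sL}$ and $s\le R^{-3}$, we find
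\[
h(Q)^{1/4}\ge n^{-L\{9/(4R)+3s\}}\ge n^{-5m/R}.
\]
By \eqref{Kprime} and \eqref{Q}, $\nu^2\ge n^{-2sm-20m/R}/18\ge n^{-22m/R}$.

\smallskip
\textit{Step 4. Constructing $W$.} Let $\Sigma$ attain $\nu$. Since $K'$ is the product of an orthogonal projection and $K_m$, we have $\|K_m\Sigma^{1/2}\|_*\ge\nu$. Choose an orthogonal matrix $V$ with $\tr(K_m\Sigma^{1/2}V)=\|K_m\Sigma^{1/2}\|_*$. Then $W=\Sigma^{1/2}V$ has both required properties. \qed

\subsection*{Proof of Proposition~\ref{prop3}}

Choose an integer $R\ge\max(16,44/\eta)$ and a power of two $q\ge\max(2,2/\eta)$. Define
\[
\ell_0=2\ell,\qquad\ell_{j+1}=2q\Lambda(\ell_j),\qquad r=\lceil5/\kappa_0\rceil,\qquad\ell'=\ell_r,
\]
and take $n_0$ with $n_0^{\kappa_0}\ge24\ell'^2$. Put $\beta=\omega_{\ell'}(w)$. If $\omega_{\ell_0}(\xi)\le\beta$ there is nothing to prove, so assume the contrary.

\smallskip
\textit{Step 1. Finding a stable range.} Each entry of $T$ is at most one in absolute value, so $\|T\|_F^2\le n^4$. The vector $\xi^{\otimes\ell'}$ is the image of $(w\otimes x_3\otimes x_4)^{\otimes\ell'}$ under a linear map of norm at most $n^{2\ell'}$. Hence
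\[
\|K_{\ell'}(\xi)\|_F\le\tr K_{\ell'}(\xi)\le n^{4\ell'}\tr K_{\ell'}(w)\le(n^5\beta)^{\ell'} .
\]
Thus $\omega_{\ell_r}(\xi)/\omega_{\ell_0}(\xi)\le n^5$. Some $j<r$ therefore satisfies $\omega_{\ell_j}(\xi)\ge n^{-\kappa_0}\alpha$, where $\alpha=\omega_{\ell_{j+1}}(\xi)>0$. Condition~\ref{cond1} holds for $\xi/\sqrt\alpha$ at level $\ell_j$. Proposition~\ref{prop2} supplies $m$ and $W$ with $2qm\le\ell_{j+1}$, $WW^T\in\Sep_m$ and
\begin{equation}\label{Wsignal}
\pE\langle\xi^{\otimes m},W\xi^{\otimes m}\rangle\ge(\alpha n^{-11/R})^m .
\end{equation}

\textit{Step 2. A lower bound on a trace.} Consider the matrix of polynomials
\[
A=T^{\boxtimes m}(W\xi^{\otimes m},w^{\otimes m},\cdot,\cdot).
\]
By the definition of $\xi$,
\[
(x_3^{\otimes m})^TA\,x_4^{\otimes m}=\langle W\xi^{\otimes m},\xi^{\otimes m}\rangle .
\]
Put $B=A^TA$ and $z=x_4^{\otimes m}$. The Cauchy--Schwarz inequality of Lemma~\ref{lem1} gives
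\[
\big(\pE\,(x_3^{\otimes m})^TAz\big)^2\le\pE\,z^TBz,\qquad
(\pE\,z^TB^kz)^2\le\pE\,z^TB^{2k}z,
\]
and also $(\pE\langle zz^T,B^{q/2}\rangle)^2\le\pE\tr B^q$. Chaining these inequalities with \eqref{Wsignal} yields
\begin{equation}\label{tracelower}
\pE\tr(A^TA)^q\ge(\alpha n^{-11/R})^{2mq}.
\end{equation}

\textit{Step 3. An upper bound on the same trace.} For standard basis vectors $e_a$ and $e_b$ of the first two modes of $T^{\boxtimes m}$, put $A_c=T^{\boxtimes m}(We_a,e_b,\cdot,\cdot)$ with $c=(a,b)$. Then
\[
\tr(A^TA)^q=\big\langle\mathcal C,(\xi^{\otimes m}\otimes w^{\otimes m})^{\otimes2q}\big\rangle,\qquad
\mathcal C_{c_1\dots c_{2q}}=\tr\big(A_{c_1}^TA_{c_2}\cdots A_{c_{2q-1}}^TA_{c_{2q}}\big).
\]
With $\Phi=\sum_cA_c\otimes A_c$ we have $\|\mathcal C\|_F^2=\tr(\Phi^T\Phi)^q$. The matrix $\Phi$ depends on $W$ only through $WW^T$. Writing $WW^T=\E uu^T$ for a random product vector $u$ gives
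\[
\Phi=\E\sum_bT^{\boxtimes m}(u,e_b,\cdot,\cdot)\otimes T^{\boxtimes m}(u,e_b,\cdot,\cdot).
\]
Each $T^{\boxtimes m}(u,e_b,\cdot,\cdot)$ is a tensor product of $m$ matrices obtained by contracting $T$ with two unit vectors. Its operator norm is therefore at most one, and $\|\Phi\|\le d_w^m$. Since $\Phi$ has at most $n^{2m}$ columns, $\|\mathcal C\|_F\le n^md_w^{mq}$.

Let $\pE_2$ be the product functional of Lemma~\ref{lem1}, with primes marking the second copy of the variables. Then
\begin{align*}
\big\|\pE(\xi^{\otimes m}\otimes w^{\otimes m})^{\otimes2q}\big\|_F^2
&=\pE_2\big[\langle\xi,\xi'\rangle^{2mq}\langle w,w'\rangle^{2mq}\big]\\
&\le\|K_{2mq}(\xi)\|_F\,\|K_{2mq}(w)\|_F\le(\alpha\beta)^{2mq}.
\end{align*}
Consequently $\pE\tr(A^TA)^q\le n^m(d_w\alpha\beta)^{mq}$. Together with \eqref{tracelower}, this gives
\[
\omega_\ell(\xi)\le\alpha\le n^{22/R+1/q}d_w\beta\le n^\eta d_w\beta . \qquad\qed
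\]

\subsection*{Proof of Theorem~\ref{theo1}}

For $p=4$ we prove the stronger statement that every pseudo-expectation of sufficiently large constant degree satisfies
\begin{equation}\label{square}
\pE\,T(x_1,\dots,x_4)^2\le C^2n^{2\varepsilon}(d_1d_2)^{1/2}\|T\|^2 .
\end{equation}
The case $p=3$ follows by adding a mode of dimension one. We may assume $\|T\|=1$. Since $n$ is only an upper bound on the sides, we may also assume that it exceeds any constant depending on $\varepsilon$, at the price of the factor $C$.

\smallskip
\textit{Step 1. Power iteration.} Let $M=T(\cdot,\cdot,x_3,x_4)$ and $B=M^TM$, and define
\[
\xi_0=x_2,\qquad\xi_{2j+1}=M\xi_{2j},\qquad\xi_{2j+2}=M^T\xi_{2j+1}.
\]
Fix a power of two $t\ge1/(4\varepsilon)$. Each $\xi_{j+1}$ arises from $w=\xi_j$ as in Proposition~\ref{prop3}, with the first two modes interchanged at alternate steps. Apply that proposition $2t$ times with $\eta=\varepsilon$, starting from $\omega_1(\xi_{2t})$. All levels and degrees involved depend only on $\varepsilon$. Since $\|K_j(x_2)\|_F\le\tr K_j(x_2)=1$ for every $j$, we obtain
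\[
\omega_1(\xi_{2t})\le(n^{2\varepsilon}d_1d_2)^t .
\]

\textit{Step 2. Returning to the objective.} The polynomial $\|x_1\|_2^2\|Mx_2\|_2^2-(x_1^TMx_2)^2$ is a sum of squares, so $\pE\,T^2\le\pE\,x_2^TBx_2$. Repeated use of $(\pE\,x_2^TB^kx_2)^2\le\pE\,x_2^TB^{2k}x_2$, followed by \eqref{length}, gives
\[
(\pE\,T^2)^{2t}\le\pE\,x_2^TB^{2t}x_2=\pE\|\xi_{2t}\|_2^2\le\sqrt n\,(n^{2\varepsilon}d_1d_2)^t .
\]
Taking the $2t$th root proves \eqref{square}.

\smallskip
\textit{Step 3. Computation.} Use each sphere equation to eliminate the square of one coordinate. The remaining monomials are linearly independent on the product of spheres. In this basis, the uniform measure has a rational, positive definite moment matrix of polynomial bit size, and all feasible moments lie in $[-1,1]$. For fixed $D$, the ellipsoid method \citep{GLS88} therefore solves \eqref{sos} to any additive accuracy $\zeta$ in time polynomial in the input size and $\log(1/\zeta)$. The largest absolute entry of $T$ is at most $\|T\|$, so it suffices to take $\zeta$ equal to that entry and add $\zeta$ to the computed value. \qed

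\subsection*{Proof of Corollary~\ref{cor1}}

Write $T(x)=\sum_Ix_IT_I(x_{p-3},\dots,x_p)$, where $x_I$ runs over the coordinates of $x_1\otimes\cdots\otimes x_{p-4}$. Each slice satisfies $\|T_I\|\le\|T\|$, and $\pE\sum_Ix_I^2=1$. By the Cauchy--Schwarz inequality and \eqref{square},
\[
(\pE\,T)^2\le\sum_I\pE\,T_I^2\le C^2n^{p-3+2\varepsilon}\|T\|^2 . \qquad\qed
\]

\subsection*{Proof of Theorem~\ref{theo2}}

Theorem~\ref{theo1} gives the upper bounds. For the lower bounds, fix $p\ge3$, $D$ and $\varepsilon>0$, and let $T\in(\R^n)^{\otimes p}$ have independent uniform $\pm1$ entries. With probability tending to one, $\|T\|=O(\sqrt n)$ \citep{TS14}. Also with probability tending to one, there is a pseudo-expectation of degree $D$ in a single unit vector $x$ such that $\pE\langle T,x^{\otimes p}\rangle\ge n^{p/4-\varepsilon}$ \citep{HKPRSS17}. Setting $x_1=\cdots=x_p=x$ makes it feasible in \eqref{sos}. Hence $\gamma_p(D)\ge(p-2)/4$. \qed

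\subsection*{Proof of Corollary~\ref{cor2}}

For (a), the maximum of $|f|$ on the sphere equals the spectral norm of the symmetric tensor of $f$ \citep{Ban38}. For (b), identify $\mathbb C^n$ with $\R^{2n}$ and put
\[
T(x,y,x',y')=\operatorname{Re}\langle x'\otimes y',M(x\otimes y)\rangle .
\]
Since $M\succeq0$, the Cauchy--Schwarz inequality gives $\|T\|=h_{\mathrm{Sep}}(M)$. Apply Theorem~\ref{theo1} in both cases. \qed

\subsection*{Lemmas and their proofs}

\begin{lemma}\label{lem1}
The following statements hold whenever the degree of $\pE$ is large enough for all terms to be defined.
\begin{enumerate}
\item[(a)] For vectors of polynomials $u$ and $v$, $(\pE\langle u,v\rangle)^2\le\pE\|u\|_2^2\;\pE\|v\|_2^2$.
\item[(b)] For a polynomial $f$, the sequence $(\pE f^{2j})^{1/j}$ is nondecreasing and is at least $(\pE f)^2$.
\item[(c)] Parts (a) and (b) also hold for $\pE_2=\pE\otimes\pE$ on two copies of the variables, with degrees counted separately in each copy. Moreover $\|K_j(\xi)\|_F^2=\pE_2\langle\xi,\xi'\rangle^{2j}$, so $\omega_j(\xi)$ is nondecreasing.
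\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the Cauchy--Schwarz inequality for a positive semidefinite form. It shows that $a_j=\pE f^{2j}$ satisfies $a_j^2\le a_{j-1}a_{j+1}$. Since $a_0=1$, part (b) follows by induction. The moment matrix of $\pE_2$ is the Kronecker square of that of $\pE$, and so is positive semidefinite. The identity in (c) follows by expanding the inner product.
\end{proof}

In the next lemma $K_j=K_j(\xi)$, and $K_j^{(\rho)}$ again denotes $K_j$ with its eigenvalues above $n^{-\rho j/2}$ set to zero.

\begin{lemma}\label{lem2}
Let $\xi$ have $d\le n$ coordinates. Let $m\ge2$ be even, $L=2m$, $R\ge16$, $s>0$, $\rho\ge0$ and $\kappa=Rs$, with $n^\kappa\ge6L^2$. Suppose that $\|K_j\|_F\le1$ for $j\le2^mm^2$, and that
\[
\|K_J^{(\rho)}\|_F\le n^{-\kappa J}\qquad\text{for }J=2^tm,\ 0\le t<m.
\]
If $N\in(\R^d)^{\otimes L}$ satisfies $\|N\|_F=1$ and $\pE\langle N,\xi^{\otimes L}\rangle\ge n^{-sL}$, then
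\[
\|N\|_{\reg}\ge\tfrac12\,n^{-L(\rho/4+s+2/R)} .
\]
\end{lemma}

\begin{proof}
We use two immediate properties of the regularized norm. First, $\|N^{\boxtimes k}\|_{\reg}=\|N\|_{\reg}^k$. Second, applying a linear map of norm $c$ to one mode multiplies the regularized norm by at most $c$. This includes contracting a mode with a vector of length $c$.

Put $J_t=2^tm$. We construct tensors $N_t$ of order $L-t$, each mode being $(\R^d)^{\otimes J_t}$. Writing $\sigma_t=\pE\,N_t(\xi^{\otimes J_t},\dots,\xi^{\otimes J_t})$, they will satisfy
\begin{equation}\label{inv}
\|N_t\|_F\le1,\qquad
\sigma_t\ge n^{J_t(-sL+t\kappa/4)},\qquad
\|N_t\|_{\reg}\le\big(n^{t/2}\|N\|_{\reg}\big)^{J_t}.
\end{equation}
The tensor $N_0=N^{\boxtimes m}$ satisfies \eqref{inv} by Lemma~\ref{lem1}(b). For $t\le m$, any tensor $X$ of the same shape as $N_t$ obeys
\begin{equation}\label{frob}
\pE\,X(\xi^{\otimes J_t},\dots,\xi^{\otimes J_t})\le\|X\|_F\,\|K_{J_t(L-t)/2}\|_F\le\|X\|_F .
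\end{equation}
Thus \eqref{inv} at an index $t\le m$ implies $\sigma_t\le1$, and hence
\begin{equation}\label{stop}
t\le4L/R\le m/2 .
\end{equation}

Suppose $N_t$ has been constructed, and write $J=J_t$ and $\Xi=\xi^{\otimes J}$. Let $P$ project onto the eigenvectors of $K_J$ with eigenvalues above $n^{-\rho J/2}$. As $\|K_J\|_F\le1$, the rank of $P$ is at most $n^{\rho J}$. Decompose
\[
N_t=P^{\otimes(L-t)}N_t+\sum_{j=1}^{L-t}N_{t,j},\qquad
N_{t,j}=\big(P^{\otimes(j-1)}\otimes(I-P)\otimes I^{\otimes(L-t-j)}\big)N_t .
\]

\textit{Case 1. The first term contributes at least $\sigma_t/2$ to $\sigma_t$.} By \eqref{frob}, its Frobenius norm is at least $\sigma_t/2$. Evaluating $N_t^{\boxtimes2}$ at the unit vector $P/\|P\|_F$ in every mode gives
\[
\|N_t\|_{\reg}^2\ge\|N_t^{\boxtimes2}\|\ge\frac{\|P^{\otimes(L-t)}N_t\|_F^2}{\|P\|_F^{L-t}}\ge\frac{\sigma_t^2}{4}\,n^{-\rho JL/2}.
\]
By \eqref{inv}, $\|N\|_{\reg}\ge\frac12n^{-t/2-sL-\rho L/4}$. The conclusion follows from \eqref{stop}.

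\smallskip
\textit{Case 2. Otherwise, some $N_{t,j}$ contributes at least $\sigma_t/(2L)$.} Write $N_{t,j}$ as a matrix $M$ whose rows are indexed by mode $j$. Then $M=(I-P)M$ and $\|M\|_F\le1$. Put
\[
H=(MM^T+n^{-J}I)^{1/2},\qquad N_{t+1}=M^TH^{-1}M .
\]
We regard $N_{t+1}$ as a tensor of order $L-t-1$ by merging each row mode with the corresponding column mode. Note that $\|H\|_F\le\sqrt2$ and $\|H^{-1}\|_F\le n^J$.

Each singular value $\mu$ of $M$ gives the eigenvalue $\mu^2/(\mu^2+n^{-J})^{1/2}\le\mu$ of $N_{t+1}$. Hence $\|N_{t+1}\|_F\le1$. Also, $N_{t+1}$ is the contraction of mode $j$ of $N_{t,j}^{\boxtimes2}$ with $H^{-1}$, so
\[
\|N_{t+1}\|_{\reg}\le n^J\|N_t\|_{\reg}^2\le\big(n^{(t+1)/2}\|N\|_{\reg}\big)^{J_{t+1}} .
\]
Finally, let $u=(I-P)\Xi$ and $v=M\Xi^{\otimes(L-t-1)}$. Then $\pE\,uu^T=K_J^{(\rho)}$, and Lemma~\ref{lem1}(a) gives
\[
\frac{\sigma_t^2}{4L^2}\le(\pE\langle u,v\rangle)^2\le\pE\,u^THu\cdot\pE\,v^TH^{-1}v
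=\langle H,K_J^{(\rho)}\rangle\,\sigma_{t+1}\le\sqrt2\,n^{-\kappa J}\sigma_{t+1}.
\]
Since $n^{\kappa J/2}\ge6L^2$, we get $\sigma_{t+1}\ge n^{\kappa J/2}\sigma_t^2$. This establishes \eqref{inv} at index $t+1\le m$.

By \eqref{stop}, Case 2 can occur at most $4L/R$ times. Case 1 must therefore occur, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Banach(1938)]{Ban38}
Banach, S. (1938). \"Uber homogene Polynome in $(L^2)$. \emph{Studia Mathematica} 7, 36--44.

\bibitem[Barak et~al.(2017)]{BKS17}
Barak, B., P.~Kothari, and D.~Steurer (2017). Quantum entanglement, sum of squares, and the log rank conjecture. In \emph{Proceedings of STOC}.

\bibitem[Bhattiprolu et~al.(2017a)]{BGGLT17}
Bhattiprolu, V., M.~Ghosh, V.~Guruswami, E.~Lee, and M.~Tulsiani (2017a). Weak decoupling, polynomial folds, and approximate optimization over the sphere. In \emph{Proceedings of FOCS}.

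\bibitem[Bhattiprolu et~al.(2017b)]{BGL17}
Bhattiprolu, V., V.~Guruswami, and E.~Lee (2017b). Sum-of-squares certificates for maxima of random tensors on the sphere. In \emph{Proceedings of APPROX/RANDOM}.

\bibitem[Christandl et~al.(2009)]{CKR09}
Christandl, M., R.~K\"onig, and R.~Renner (2009). Postselection technique for quantum channels with applications to quantum cryptography. \emph{Physical Review Letters} 102, 020504.

\bibitem[Gowers(2001)]{Gow01}
Gowers, W.~T. (2001). A new proof of Szemer\'edi's theorem. \emph{Geometric and Functional Analysis} 11, 465--588.

\bibitem[Gr\"otschel et~al.(1988)]{GLS88}
Gr\"otschel, M., L.~Lov\'asz, and A.~Schrijver (1988). \emph{Geometric Algorithms and Combinatorial Optimization}. Springer.

\bibitem[Harrow and Montanaro(2013)]{HM13}
Harrow, A.~W. and A.~Montanaro (2013). Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{Journal of the ACM} 60(1), Article 3.

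\bibitem[He et~al.(2010)]{HLZ10}
He, S., Z.~Li, and S.~Zhang (2010). Approximation algorithms for homogeneous polynomial optimization with quadratic constraints. \emph{Mathematical Programming} 125, 353--383.

\bibitem[Hillar and Lim(2013)]{HL13}
Hillar, C.~J. and L.-H. Lim (2013). Most tensor problems are NP-hard. \emph{Journal of the ACM} 60(6), Article 45.

\bibitem[Hopkins et~al.(2017)]{HKPRSS17}
Hopkins, S.~B., P.~Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm, and D.~Steurer (2017). The power of sum-of-squares for detecting hidden structures. In \emph{Proceedings of FOCS}.

\bibitem[Hopkins et~al.(2015)]{HSS15}
Hopkins, S.~B., J.~Shi, and D.~Steurer (2015). Tensor principal component analysis via sum-of-squares proofs. In \emph{Proceedings of COLT}.

\bibitem[Hopkins and Tiegel(2026)]{HT26}
Hopkins, S.~B. and S.~Tiegel (2026). Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.

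\bibitem[Khot and Naor(2008)]{KN08}
Khot, S. and A.~Naor (2008). Linear equations modulo 2 and the $L_1$ diameter of convex bodies. \emph{SIAM Journal on Computing} 38, 1448--1463.

\bibitem[Lieb(1989)]{Lieb89}
Lieb, E.~H. (1989). Two theorems on the Hubbard model. \emph{Physical Review Letters} 62, 1201--1204.

\bibitem[Montanaro(2013)]{Mon13}
Montanaro, A. (2013). Weak multiplicativity for random quantum channels. \emph{Communications in Mathematical Physics} 319, 535--555.

\bibitem[Richard and Montanari(2014)]{RM14}
Richard, E. and A.~Montanari (2014). A statistical model for tensor PCA. In \emph{Advances in Neural Information Processing Systems} 27.

\bibitem[Sion(1958)]{Sion58}
Sion, M. (1958). On general minimax theorems. \emph{Pacific Journal of Mathematics} 8, 171--176.

\bibitem[So(2011)]{So11}
So, A.~M.-C. (2011). Deterministic approximation algorithms for sphere constrained homogeneous polynomial optimization problems. \emph{Mathematical Programming} 129, 357--382.

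\bibitem[Tomioka and Suzuki(2014)]{TS14}
Tomioka, R. and T.~Suzuki (2014). Spectral norm of random tensors. arXiv:1407.1870.

\end{thebibliography}

\end{document}
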